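\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[Weak uniqueness and its failure]
{On weak uniqueness for diffusion processes with $B(\bR^{2},VMO)$
coefficients and on its failure in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

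\begin{document}

\begin{abstract}
Weak uniqueness is proved for uniformly nondegenerate It\^o equations whose
diffusion matrix $a$ is merely measurable in $(t,x^1,x^2)$ and almost VMO in
the remaining variables, provided that $a^{11}+a^{22}$ is almost VMO in $x$.
Krylov obtained this only among ``good'' solutions and left the general case
open. The condition on $a^{11}+a^{22}$ is shown to be indispensable: for every
$\varepsilon>0$ there is a uniformly nondegenerate diagonal matrix $a(t,x)$,
$x\in\bR^2$, with $|\tr a-1|\le\varepsilon$, for which weak uniqueness fails
even among solutions with two-sided Gaussian bounds on their densities.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge3$. For $x\in\bR^d$ put $x'=(x^1,x^2)$ and $x''=(x^3,\dots,x^d)$.
We fix $\delta\in(0,1)$ and $K\geq0$ and let $\bS_\delta$ be the set of
symmetric matrices, of a size clear from the context, with eigenvalues in
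$[\delta,\delta^{-1}]$. Given Borel functions $a:\bR^{d+1}\to\bS_\delta$ and
$b:\bR^{d+1}\to\bR^d$ with $|b|\le K$, we study the It\^o equation
\begin{equation}\label{sde}
x_t=x_0+\int_0^t\sqrt{2a}\,(t_0+s,x_s)\,dw_s+\int_0^tb(t_0+s,x_s)\,ds
\end{equation}
and the operator
$$
Lu=\partial_tu+a^{ij}D_{ij}u .
$$
Equation \eqref{sde} is always solvable on a suitable probability space
\cite[Section 2.6]{Kr80}. The question is whether all its solutions have the
same distribution (weak uniqueness).

They do if $a$ is continuous in $x$ uniformly in $t$, and also for
time-independent $a$ in the plane; see \cite{SV}. Certain discontinuous
matrices are treated in \cite{Kr04} and \cite{Kim}. For general measurable
$a(x)$ in three or more dimensions the answer is negative, by the examples of
Nadirashvili \cite{Na} and Safonov \cite{Sa}.

Dong and Krylov \cite{DK} considered matrices that are measurable in $(t,x')$
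and almost VMO in $x''$, with a regularity condition on
$$
\tr_2a=a^{11}+a^{22},
$$
and solved the corresponding parabolic equations in $W^{1,2}_p$ for $p$
slightly above $2$. This is too little for It\^o's formula. Krylov \cite{Kr19}
then worked with the mixed norms
$$
\|f\|_{L_{p,q}}^q=\int_{\bR^{d-2}}\Big(\int_{\bR^3}|f|^p\,dx'dt\Big)^{q/p}dx''.
$$
He called a solution of \eqref{sde} ``good'' if its Green's function on bounded
time intervals is in the dual of a suitable $L_{p,q}$, and proved that good
solutions exist and share one distribution. He left open whether there are
other solutions. His later work, for instance \cite{Kr24}, allows singular
drifts but requires $a$ to be almost VMO in all space variables.

We prove two results. The first is that under the assumption of \cite{Kr19}
weak uniqueness holds unconditionally, and every solution is good. The second
is that the condition on $\tr_2a$ cannot be removed, not even if one looks only
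at good solutions. The example lives in two space dimensions. To our knowledge,
it was not known before that weak uniqueness can fail for a uniformly
nondegenerate time-dependent diffusion in the plane.

For the first result we treat the Green's measure of an arbitrary solution as a
weight. It satisfies a weak $A_\infty$ condition, an observation in the spirit
of Fabes and Stroock \cite{FS}. On sets that do not depend on $x''$ it behaves
better, because of the planar estimate of Krylov \cite{Kr70}. Such sets turn out
to carry most of the large values of the Hessian of a solution, and a level set
argument of Caffarelli--Peral type \cite{CP} then gives a weighted estimate. The
results of \cite{Kr19} are not used.

The second result is obtained by convex integration \cite{MS}, in its Baire
category form \cite{Ki,DS}. Laminates were used to disprove a priori estimates
for nondivergence equations by Astala, Faraco, and Sz\'ekelyhidi \cite{AFS},
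by Le, Sun, and Tran \cite{LST}, and, with oscillations alternating between
space and time, by Dong and Li \cite{DL}. Those papers make the derivatives of
one solution large. We apply the method to a pair of solutions of the adjoint
equation and force them to have the same coefficients.

\section{Main results}

For $z=(t,x)$ let
$$
Q_r(z)=(t-r^2,t+r^2)\times B_r'(x')\times B_r''(x''),
$$
where $B'_r$ and $B''_r$ are open balls in $\bR^2$ and $\bR^{d-2}$. These
cylinders are the balls of the parabolic metric
$\max(|t-s|^{1/2},|x'-y'|,|x''-y''|)$. If $Q=Q_r(z)$, then
$\kappa Q=Q_{\kappa r}(z)$. We write $\|\cdot\|_p$ for the norm in
$L_p(\bR^{d+1})$ and
$$
[f]_{p,Q}=\Big(\frac1{|Q|}\int_Q|f|^p\,dxdt\Big)^{1/p}.
$$
The space $W^{1,2}_p$ consists of functions with
$u,\partial_tu,Du,D^2u\in L_p$. By $a_{B''}(t,x')$ we denote the average of $a$
over $x''\in B''$, and by $a_{B'\times B''}(t)$ its average over
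$x\in B'\times B''$. Fix $R_0>0$.

\begin{assumption}[$\theta$]\label{ass}
For every cylinder $Q=J\times B'\times B''$ of radius at most $R_0$,
\begin{gather}
[a-a_{B''}]_{1,Q}\le\theta,\label{A1}\\
[\tr_2a_{B''}-\tr_2a_{B'\times B''}]_{1,Q}\le\theta.\label{A2}
\end{gather}
\end{assumption}

This is the assumption of \cite{Kr19}. Each of our cylinders is made up of two
cylinders used there, and the factor $2$ in \eqref{sde} is only a
normalization.

\begin{theorem}\label{main}
For every $p_*>2$ there is $\theta=\theta(d,\delta,p_*)>0$ such that, under
Assumption \ref{ass} $(\theta)$, the following holds for every $(t_0,x_0)$.

(i) All solutions of \eqref{sde}, on any probability spaces, have the same
distribution.

(ii) Let $T\in(0,\infty)$, $p,q\in[p_*,\infty)$, and $4/p+(d-2)/q<2$. Then for
every solution and every Borel $f\ge0$
\begin{equation}\label{good}
E\int_0^Tf(t,x_t)\,dt\le N\|f\|_{L_{p,q}},
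\end{equation}
where $N=N(d,\delta,K,R_0,p_*,p,q,T)$.
\end{theorem}

In \cite{Kr19} a solution is called good if \eqref{good} holds for some
$p\in(2,5/2)$ close to $2$ and some $q>(d-2)p/(2p-4)$. The last inequality is
the one in (ii), and it implies $q>p$. So (ii) with $p_*=p$ says that every
solution is good.

\begin{corollary}
If $a$ is independent of $t$ and satisfies \eqref{A1} with sufficiently small
$\theta=\theta(d,\delta)$, then weak uniqueness holds for \eqref{sde}.
\end{corollary}

\begin{proof}
Girsanov's theorem removes $b$, and a random time change replaces $a$ with
$a/\tr_2a$; see \cite[Sections 6.4, 6.5]{SV}. The new matrix satisfies
\eqref{A1} with $N(d,\delta)\theta$ in place of $\theta$, and for it the left-hand
side of \eqref{A2} is zero.
\end{proof}

For time-dependent $a$ the situation is different.

\begin{theorem}\label{counter}
For every $\varepsilon>0$ there exist $\delta>0$ and a diagonal $2\times2$
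matrix $a(t,x)\in\bS_\delta$, which is Borel on $\bR\times\bR^2$, equals a constant
matrix $a_0$ outside a bounded set, satisfies
$$
|\tr a-1|\le\varepsilon,
$$
and has the following properties.

(i) The equation $dx_t=\sqrt{2a}\,(t,x_t)\,dw_t$, $x_0=0$, has two solutions with
different one-dimensional distributions. Their densities $\rho^\pm(t,x)$
satisfy $N^{-1}g\le\rho^\pm\le Ng$ for some constant $N$, where $g(t,\cdot)$ is
the density of $\sqrt{2a_0}\,w_t$.

(ii) There is $f\in C_0^\infty(\bR^3)$ for which $Lu=f$ has no solution in
$W^{1,2}_{1,\rm loc}(\bR^3)$.
\end{theorem}

\begin{remark}
Add $d-2$ independent Brownian coordinates to these two processes. The matrix
$\diag(a,1,\dots,1)$ does not depend on $x''$ and satisfies Assumption
\ref{ass} $(2\varepsilon)$. Both solutions are good, since their densities are
dominated by a multiple of a Gaussian one. Thus \eqref{A2} cannot be omitted
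from Theorem \ref{main}, nor from the uniqueness theorems of \cite{Kr19}, and
$\theta$ cannot be taken independent of $\delta$. In the plane, $\tr a\equiv1$
implies weak uniqueness for every $\delta$ by Theorem \ref{main}, whereas no
fixed positive bound on $|\tr a-1|$ does. We do not determine the best
dependence of $\theta$ on $\delta$.
\end{remark}

Theorems \ref{main} and \ref{counter} are proved in Sections \ref{secmain} and
\ref{seccounter}. The latter section can be read independently.

\section{Preliminary results}\label{secprel}

We use three known facts. The first is Krylov's estimate
\cite[Chapter 2]{Kr80}. If $y_t$ is a continuous $m$-dimensional
$(\cF_t)$-martingale with $d\langle y\rangle_t=2\alpha_t\,dt$ and
$\alpha_t\in\bS_\delta$, then for any stopping time $\gamma$ and Borel $f\ge0$,
on $\{\gamma<\infty\}$,
\begin{equation}\label{K}
E\Big[\int_\gamma^{\gamma+8}f(t,y_t)\,dt\,\Big|\,\cF_\gamma\Big]
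\le N(m,\delta)\|f\|_{L_{m+1}(\bR^{m+1})} .
\end{equation}
Moreover, It\^o's formula applies to $u(t,y_t)$ up to the exit time from a
cylinder in which $u$ is of class $W^{1,2}_{m+1}$.

The second is \cite[Theorem 2.6]{DK}, which also holds for $d=2$. There is
$\gamma_0=\gamma_0(\delta)>0$ with the following property. Let
$\bar a=\bar a(t,x')\in\bS_{\delta^3/2}$, let $\tr_2\bar a$ depend only on $t$,
and put $\bar L=\partial_t+\bar a^{ij}D_{ij}$. Then for $2<p<2+\gamma_0$ the
operator $\bar L-1$ maps $W^{1,2}_p(\bR^{d+1})$ onto $L_p(\bR^{d+1})$, and
\begin{equation}\label{DK}
\|u\|_{W^{1,2}_p}\le N(d,\delta,p)\|\bar Lu-u\|_p .
\end{equation}

The third is a special case of \cite[Theorem 1.1]{DKL}. Let $\mathbb B$ be a
compact set of positive definite $2\times2$ matrices, $C=(0,S)\times B_2'$, and
$F\in L_6(C)$. Then the Bellman equation
\begin{equation}\label{bellman}
\partial_sU+\max_{\beta\in\mathbb B}\beta^{ij}D_{ij}U+F=0
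\end{equation}
has a solution that vanishes for $s=S$ and on the lateral boundary of $C$, with
$\|U\|_{W^{1,2}_6(C)}\le N(\mathbb B,S)\|F\|_{L_6(C)}$.

By parabolic scaling we may take $R_0=1$, and we let $\theta\le1$. Fix exponents
$$
2<p_0<p_1<p_2<p_3<\min(p_*,2+\gamma_0),\qquad \frac12-\frac1{p_3}<\frac1{d+3},
$$
and put $\sigma=1/p_0-1/p_1$. In this section and the next, constants $N$
depend only on $d,\delta,p_*$ unless we say otherwise.

Assumption \ref{ass} is used only through the following consequence. For every
$Q$ of radius at most $1$ there is $\bar a$ as in \eqref{DK}, smooth with
bounded derivatives, such that $2\delta\le\tr_2\bar a\le2/\delta$ and
\begin{equation}\label{model}
[a-\bar a]_{1,Q}\le N\theta .
\end{equation}
Indeed, as in \cite{Kr19}, one takes
$a_{B''}\tr_2a_{B'\times B''}/\tr_2a_{B''}$, and then one mollifies it.

We also need two standard facts on $W^{1,2}_{p_0}$ in a cylinder $Q$ of fixed
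size. By the Poincar\'e inequality there is an affine function $\ell(x)$ with
\begin{equation}\label{poincare}
\|u-\ell\|_{W^{1,2}_{p_0}(Q)}\le N\|D^2u\|_{L_{p_0}(Q)}+N\|Lu\|_{L_{p_0}(Q)} .
\end{equation}
By the choice of exponents, the norm of $u$ in $W^{1,2}_{p_0}(Q)$ controls those
of $u$ and $Du$ in $L_{p_3}(Q)$.

\begin{lemma}\label{barrier}
Let $C'=(0,8)\times B_2'$, let $\Gamma'\subset C'$ be a Borel set, and let
$h(t)\in[2\delta,2/\delta]$ be a Borel function. There is a function $u$ on $C'$
such that
$$
0\le u\le N|\Gamma'|^{1/p_0},\qquad\|u\|_{W^{1,2}_6(C')}\le N,
$$
and, almost everywhere, for all $2\times2$ matrices $\alpha\in\bS_\delta$,
\begin{equation}\label{super}
\partial_tu+\alpha^{ij}D_{ij}u\le-I_{\Gamma'}+|\tr\alpha-h|\,|D^2u| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathbb B$ consist of the symmetric matrices with trace $1$ and
eigenvalues at least $\delta^2/2$. Put $S=16/\delta$ and
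$s(t)=\int_0^th$. Define $F(s(t),y)=I_{\Gamma'}(t,y)/h(t)$ for $(t,y)\in C'$
and $F=0$ elsewhere. Let $U$ solve \eqref{bellman} and set
$u(t,y)=U(s(t),y)$. The bound in $W^{1,2}_6$ is clear, and \eqref{super} follows
by taking $\beta=\alpha/\tr\alpha$ in \eqref{bellman}.

For some Borel $\mathbb B$-valued function $\beta$ we have
$\partial_sU+\beta^{ij}D_{ij}U=-F$, so $U\ge0$ by the maximum principle. Let
$\beta_n$ be smooth and $\mathbb B$-valued, with bounded derivatives, and let
$\beta_n\to\beta$ a.e. in $C$. Solve
$\partial_sv_n+\beta_n^{ij}D_{ij}v_n-v_n=-F$ in $\bR^3$. By classical theory
$v_n\ge0$ and $v_n\in W^{1,2}_6$. Estimate \eqref{DK} for $d=2$ and the embedding
$W^{1,2}_{p_0}(\bR^3)\subset L_\infty$ give $v_n\le N|\Gamma'|^{1/p_0}$. By the
parabolic Aleksandrov estimate,
$$
U\le e^{S-s}v_n+N\big\|\,|\beta_n-\beta|\,|D^2U|\,\big\|_{L_3(C)} ,
$$
and the last term tends to zero.
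\end{proof}

For an arbitrary solution of \eqref{sde} with $b=0$ and $t_0=0$, define its
Green's measure by
$$
G(\Gamma)=E\int_0^\infty I_\Gamma(t,x_t)\,dt .
$$
It is absolutely continuous by \eqref{K}. A subset of $Q=J\times B'\times B''$
will be called \emph{flat} if it has the form $\Gamma'\times B''$.

\begin{lemma}\label{weight}
Let $Q$ have radius at most $1/2$ and let $\Gamma\subset Q$ be a Borel set. Then
\begin{equation}\label{w1}
G(\Gamma)\le N(|\Gamma|/|Q|)^{1/(d+1)}G(2Q).
\end{equation}
If $\Gamma$ is flat, then
\begin{equation}\label{w2}
G(\Gamma)\le N\big((|\Gamma|/|Q|)^{1/p_0}+\theta^{1/(2d+2)}\big)G(2Q).
\end{equation}
\end{lemma}

\begin{proof}
Rescale so that $Q$ has radius $1$. Put $\tau_0=0$. For $k\geq1$ let $\gamma_k$
be the first time $t\ge\tau_{k-1}$ at which $(t,x_t)\in\bar Q$, and let $\tau_k$
be the first exit time from $2Q$ after $\gamma_k$. On $\{\gamma_k<\infty\}$
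write $E_k$ for the expectation given $\cF_{\gamma_k}$. There we have
$\tau_k-\gamma_k\le8$ and
$$
1\le E_k\big(|x_{\tau_k}-x_{\gamma_k}|^2+\tau_k-\gamma_k\big)
\le NE_k(\tau_k-\gamma_k).
$$
Hence $\sum_kP(\gamma_k<\infty)\le NG(2Q)$. It therefore suffices to bound
$$
e_k=E_k\int_{\gamma_k}^{\tau_k}I_\Gamma(t,x_t)\,dt
$$
by the factors in front of $G(2Q)$ in \eqref{w1} and \eqref{w2}. For \eqref{w1}
this is \eqref{K}.

Let $\Gamma=\Gamma'\times B''$. Take $\bar a$ from \eqref{model} for $2Q$, put
$h=\tr_2\bar a$, and take $u$ from Lemma \ref{barrier}, translated to the
projection of $2Q$ on the $(t,x')$-space. It\^o's formula for $u(t,x_t')$ and
\eqref{super} yield
$$
e_k\le N|\Gamma'|^{1/p_0}+
\Big(E_k\int_{\gamma_k}^{\tau_k}|\tr_2a-h|^2(t,x_t)\,dt\Big)^{1/2}
\Big(E_k\int_{\gamma_k}^{\tau_k}|D^2u|^2(t,x'_t)\,dt\Big)^{1/2}.
$$
The first expectation is at most $N\theta^{1/(d+1)}$ by \eqref{K} for $x_t$ and
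\eqref{model}. The second is at most $N\|D^2u\|_{L_6}^2\le N$ by \eqref{K} for
the planar martingale $x_t'$.
\end{proof}

The next lemma explains the role of flat sets. For smooth $u$ put
$$
\omega(Q)=[Lu]_{p_0,4Q}+\theta^\sigma[D^2u]_{p_1,4Q}.
$$

\begin{lemma}\label{decomp}
Let $u$ be smooth and let $4Q$ have radius at most $1$. Then
$|D^2u|\le H(t,x')+R(t,x)$ a.e. in $2Q$, where $H,R\geq0$ and
$$
[H]_{p_3,2Q}\le N[D^2u]_{p_0,4Q}+N[Lu]_{p_0,4Q},\qquad
[R]_{p_0,2Q}\le N\omega(Q).
$$
\end{lemma}

\begin{proof}
After scaling and translation $Q=Q_1(0)$. Take $\bar a$ from \eqref{model} for
$4Q$ and let
$$
M=[D^2u]_{p_0,4Q}+[Lu]_{p_0,4Q}.
$$
Since $\bar Lu=Lu+(\bar a-a)^{ij}D_{ij}u$, H\"older's inequality gives
$[\bar Lu]_{p_0,4Q}\le N\min(M,\omega(Q))$. Solve
$\bar Lv-v=e^tI_{4Q}\bar Lu$ in $W^{1,2}_{p_0}$ and put $u_1=e^{-t}v$. Then
$\bar Lu_1=\bar Lu$ in $4Q$ and
$$
\|u_1\|_{W^{1,2}_{p_0}(4Q)}\le N\min(M,\omega(Q)).
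$$
We take $R=|D^2u_1|$.

With $\ell$ from \eqref{poincare} for $4Q$, the function $u_2=u-\ell-u_1$
satisfies $\bar Lu_2=0$ in $4Q$ and $\|u_2\|_{W^{1,2}_{p_0}(4Q)}\le NM$. It is
smooth in $4Q$ because $\bar a$ is smooth, and all its derivatives in $x''$
satisfy the same equation. If $\bar Lv=0$ in $4Q$ and $2\le r<r'\le4$, then
\eqref{DK} applied to a cut-off of $v$ shows that
$$
\|v\|_{W^{1,2}_{p_3}(rQ)}\le N(r,r')\big\|\,|v|+|Dv|\,\big\|_{L_{p_3}(r'Q)} .
$$
For $v=u_2$ the right-hand side is at most $NM$ by embedding. Applying the
inequality successively to $D_{x''}u_2,D^2_{x''}u_2,\dots$ on shrinking
cylinders, we get
$$
\|D^k_{x''}D^2u_2\|_{L_{p_3}(2Q)}\le NM,\qquad k=0,\dots,d.
$$
By the Sobolev embedding in the variables $x''$, the function
$$
H(t,x')=\sup_{x''\in B_2''}|D^2u_2(t,x',x'')|
$$
satisfies $[H]_{p_3,2Q}\le NM$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}

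Let $\cS$ be the Schwartz class on $\bR^{d+1}$. Put
$\bM_pf(z)=\sup_{Q\ni z}[f]_{p,Q}$, and for $u\in\cS$ introduce the open sets
$$
\Omega_\lambda=\{\bM_{p_0}D^2u>\lambda\}.
$$
By the maximal theorem,
\begin{equation}\label{weak}
|\Omega_\lambda|\le N\lambda^{-p}\|D^2u\|_p^p,\qquad p=p_0,\ p_2 .
\end{equation}

\begin{lemma}\label{cover}
If $|\Omega_\lambda|\le|Q_1(0)|$, then $\Omega_\lambda$ is covered by cylinders $Q^j$
of radius at most $1/4$ such that
$$
\sum_jI_{2Q^j}\le NI_{\Omega_\lambda},\qquad[D^2u]_{p_0,8Q^j}\le\lambda .
$$
Furthermore, let $\kappa\ge19^{d+2}$ and $\varepsilon\in(0,1]$. If
$\omega(Q^j)\le\varepsilon\lambda$, then
$\Omega_{\kappa\lambda}\cap Q^j\subset\Gamma_1\cup\Gamma_2$, where
$\Gamma_1,\Gamma_2\subset Q^j$, the set $\Gamma_1$ is flat, and
$$
|\Gamma_1|\le N\kappa^{-p_3}|Q^j|,\qquad|\Gamma_2|\le N\varepsilon^{p_0}|Q^j| .
$$
\end{lemma}

\begin{proof}
For $z\in\Omega_\lambda$ let $r(z)$ be a quarter of the parabolic distance from
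$z$ to the complement of $\Omega_\lambda$. By Vitali's lemma there are cylinders
$Q^j=Q_{r(z_j)}(z_j)$ that cover $\Omega_\lambda$ and whose dilates by $1/5$ are
disjoint. Since $4Q^j\subset\Omega_\lambda$, we have $r(z_j)\le1/4$. If
$z\in2Q^j$, then $r(z_j)/2\le r(z)\le2r(z_j)$, which bounds the overlap of the
$2Q^j$. The cylinder $8Q^j$ contains a point $z^*\notin\Omega_\lambda$, so
$[D^2u]_{p_0,8Q^j}\le\lambda$.

If a cylinder $Q$ meets $Q^j$ and is not contained in $2Q^j$, then $z^*\in19Q$,
so that $[D^2u]_{p_0,Q}\le\kappa\lambda$. Thus, with $H$ and $R$ from Lemma
\ref{decomp}, on $\Omega_{\kappa\lambda}\cap Q^j$ we have
$$
\bM_{p_0}(HI_{2Q^j})+\bM_{p_0}(RI_{2Q^j})>\kappa\lambda .
$$
The first term is dominated by the analogous maximal function, in the variables
$(t,x')$, of $H$ restricted to the projection of $2Q^j$. Let $\Gamma_1$ be the
part of $Q^j$ where this function of $(t,x')$ exceeds $\kappa\lambda/2$, and let
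$\Gamma_2$ be the part where the second term does. The bounds on their measures
follow from the maximal theorem, since $[H]_{p_3,2Q^j}\le N\lambda$ and
$[R]_{p_0,2Q^j}\le N\varepsilon\lambda$.
\end{proof}

We apply this lemma twice, first to Lebesgue measure and then to $G$.

\begin{lemma}\label{unweighted}
If $\theta=\theta(d,\delta,p_*)$ is small enough, then for all $u\in\cS$ and all
$Q$ of radius at most $1$
\begin{gather}
\|u\|_{W^{1,2}_{p_2}}\le N\|Lu\|_{p_2}+N\|u\|_{p_2},\label{global}\\
[D^2u]_{p_2,4Q}\le N[Lu]_{p_2,8Q}+N[D^2u]_{p_0,8Q}.\label{reverse}
\end{gather}
In addition, there is $\lambda_0=\lambda_0(d,\delta,p_*,K)\geq1$ such that for
$\lambda\ge\lambda_0$
\begin{equation}\label{resolvent}
\lambda\|u\|_{p_2}\le N\|Lu+b^iD_iu-\lambda u\|_{p_2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{weak}, Lemma \ref{cover} applies for
$\lambda\ge\lambda_1:=N\|D^2u\|_{p_0}$. Treating separately the cylinders with
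$\omega(Q^j)>\varepsilon\lambda$, we find for these $\lambda$ that
$$
|\Omega_{\kappa\lambda}|\le N(\kappa^{-p_3}+\varepsilon^{p_0})|\Omega_\lambda|
+\big|\{\bM_{p_0}Lu+\theta^\sigma\bM_{p_1}D^2u>\varepsilon\lambda\}\big| .
$$
For $\lambda<\lambda_1$ we estimate $|\Omega_{\kappa\lambda}|$ by \eqref{weak} with
$p=p_0$. Multiply by $\lambda^{p_2-1}$ and integrate. For the finite quantity
$Y=\|\bM_{p_0}D^2u\|_{p_2}^{p_2}\ge\|D^2u\|_{p_2}^{p_2}$ the maximal theorem gives
\begin{multline*}
Y\le N\kappa^{p_2-p_0}\|D^2u\|_{p_0}^{p_2}
+N\kappa^{p_2}(\kappa^{-p_3}+\varepsilon^{p_0})Y\\
+N(\kappa/\varepsilon)^{p_2}\big(\|Lu\|_{p_2}^{p_2}+\theta^{\sigma p_2}Y\big).
\end{multline*}
Choosing $\kappa$ large, then $\varepsilon$ small, and then $\theta$ small, we
obtain
\begin{equation}\label{basic}
\|D^2u\|_{p_2}\le N\|Lu\|_{p_2}+N\|D^2u\|_{p_0}.
\end{equation}

If $u$ is supported in a cylinder of sufficiently small fixed radius, H\"older's
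inequality allows us to absorb the last term. A partition of unity and the
interpolation inequality for $Du$ then give \eqref{global}.

To prove \eqref{reverse}, rescale $Q$ to radius $1$, which preserves
\eqref{model}. Apply \eqref{basic} to $\zeta(u-\ell)$, where
$\zeta\in C_0^\infty(8Q)$ equals $1$ on $4Q$ and $\ell$ comes from
\eqref{poincare} for $8Q$. By embedding, all terms on the right other than
$\|\zeta Lu\|_{p_2}$ are bounded by $N\|u-\ell\|_{W^{1,2}_{p_0}(8Q)}$, and
\eqref{reverse} follows from \eqref{poincare}.

For \eqref{resolvent} we use Agmon's device (see \cite{Kr08}). Adjoin a variable
$y\in\bR$ to $x''$. The matrix $\diag(a,1)$ satisfies \eqref{model} with a larger
$N$, so after decreasing $\theta$ we have \eqref{global} for $L+D_{yy}$. Apply it
to $u(t,x)\zeta(y)\cos(\sqrt\lambda\,y)$ with a fixed nonzero
$\zeta\in C_0^\infty(\bR)$. For $\lambda\geq1$ this gives
$$
\lambda\|u\|_{p_2}+\sqrt\lambda\|Du\|_{p_2}\le
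N\|Lu-\lambda u\|_{p_2}+N\sqrt\lambda\|u\|_{p_2}+N\|Du\|_{p_2},
$$
which implies \eqref{resolvent} for large $\lambda$.
\end{proof}

In the following lemma the measure and the operator come from two different
matrices.

\begin{lemma}\label{weighted}
Let $a$ and $\tilde a$ satisfy Assumption \ref{ass} with sufficiently small
$\theta=\theta(d,\delta,p_*)$. Let $G$ be the Green's measure of any solution of
\eqref{sde} with $b=0$, $t_0=0$, and put
$\tilde L=\partial_t+\tilde a^{ij}D_{ij}$. Suppose that $u\in\cS$ vanishes for
$t\ge T>0$ and that $\sup|\tilde Lu|+\|D^2u\|_{p_2}\le1$. Then
$$
G(\{|D^2u|>\lambda\})\le N(T+2)\lambda^{-p_2/p_0},\qquad\lambda\ge1 .
$$
\end{lemma}

\begin{proof}
We use Lemmas \ref{cover} and \ref{unweighted} for $\tilde L$. By \eqref{weak},
$|\Omega_\lambda|\le|Q_1(0)|$ for $\lambda\ge N$. For such $\lambda$,
inequality \eqref{reverse} shows that
$$
\omega(Q^j)\le1+N\theta^\sigma(1+\lambda)\quad\text{for all }j.
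$$
So $\omega(Q^j)\le\varepsilon\lambda$ for all $j$, provided that
$N\theta^\sigma\le\varepsilon/4$ and $\lambda\ge\lambda_1:=N+2/\varepsilon$.
Apply \eqref{w2} to the sets $\Gamma_1$ and \eqref{w1} to the sets $\Gamma_2$, and
sum over $j$. For $\lambda\ge\lambda_1$ we get
$$
G(\Omega_{\kappa\lambda})\le N\big(\kappa^{-p_3/p_0}+\varepsilon^{p_0/(d+1)}
+\theta^{1/(2d+2)}\big)G(\Omega_\lambda).
$$
Choose $\kappa$, $\varepsilon$, and $\theta$, in this order, so that the factor on
the right is at most $\kappa^{-p_2/p_0}$. Then
$$
G(\Omega_{\kappa^k\lambda_1})\le\kappa^{-kp_2/p_0}G(\Omega_{\lambda_1}),\qquad k\ge0.
$$
Each point of $\Omega_{\lambda_1}$ lies in a cylinder that is contained in
$\Omega_{\lambda_1}$ and meets $\{t<T\}$. Such a cylinder has radius at most $1$.
Hence $\Omega_{\lambda_1}\subset\{t<T+2\}$ and $G(\Omega_{\lambda_1})\le T+2$. It
remains to note that $\{|D^2u|>\lambda\}\subset\Omega_\lambda\cap\{t<T\}$.
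\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $t_0=0$. Let $a_n,b_n$ be mollifications of $a,b$ with
nonnegative kernels, converging to $a,b$ almost everywhere. The $a_n$ satisfy
Assumption \ref{ass} with the same $\theta$. Put
$L_n=\partial_t+a_n^{ij}D_{ij}$.

(i) By Girsanov's theorem \cite[Section 6.4]{SV} we may assume that $b=0$. Take
$f\in C_0^\infty(\bR^{d+1})$ vanishing for $t\ge T>0$, and let $u_n$ be the
classical solution of $L_nu_n=-f$, bounded on finite time intervals, that
vanishes for $t\ge T$. Let $\chi(t)$ be smooth, with $\chi=1$ for $t\ge0$ and
$\chi=0$ for $t\le-1$. Then $\chi u_n\in\cS$. Comparison with a multiple of
$\exp(N(T-t)-\sqrt{1+|x|^2})$ shows that $e^{|x|}u_n$ is bounded for $t\ge-1$,
uniformly in $n$. By \eqref{global},
$$
\sup_n\big(\sup|L_n(\chi u_n)|+\|D^2(\chi u_n)\|_{p_2}\big)<\infty .
$$

Let $x_t$ be any solution of \eqref{sde} and $G$ its Green's measure. Since
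$p_2/p_0>1$, Lemma \ref{weighted} with $\tilde a=a_n$ shows that the functions
$|D^2u_n|$ are uniformly integrable with respect to the finite measure obtained
by restricting $G$ to $[0,T]\times\bR^d$. By It\^o's formula,
$$
E\int_0^Tf(t,x_t)\,dt=u_n(0,x_0)+\int_{[0,T]\times\bR^d}
(a-a_n)^{ij}D_{ij}u_n\,dG .
$$
The matrices $a-a_n$ are uniformly bounded and tend to zero $G$-almost
everywhere, so the last integral tends to zero. Therefore the left-hand side
equals $\lim u_n(0,x_0)$ and does not depend on the solution. By continuity of
paths, the distribution of $x_t$ is uniquely determined for each $t$. As this
holds for every starting point $(t_0,x_0)$, weak uniqueness follows from
\cite[Theorem 6.2.3]{SV}.

(ii) Now $N$ may depend on all the parameters listed in the theorem. Let $x^n_t$
solve \eqref{sde} with $a_n,b_n$ in place of $a,b$. The distributions of $x^n$ are
tight, and their limit points are distributions of solutions of \eqref{sde}
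\cite[Section 2.6]{Kr80}. By (i), $x^n$ converges to $x$ in distribution.

Put $z_0=(0,x_0)$ and $r_0=\lambda_0^{-1/2}$, and let $r\le r_0$. Take a smooth
$f\ge0$ with compact support in the annulus
$Q_r(z_0)\setminus\bar Q_{r/4}(z_0)$. Let $u_n\in\cS$ be the nonnegative solution of
$$
L_nu_n+b_n^iD_iu_n-r^{-2}u_n=-f .
$$
By \eqref{resolvent}, $\|u_n\|_{p_2}\le Nr^2\|f\|_{p_2}$. In $Q_{r/4}(z_0)$ we have
$L_nu_n+b_n^iD_iu_n\ge0$, so the local maximum estimate for subsolutions
\cite[Chapter VII]{Li} gives $u_n(z_0)\le N[u_n]_{p_2,Q_{r/4}(z_0)}$. Also
$E\int_0^\infty f(t,x_t^n)\,dt\le e\,u_n(z_0)$. In the limit,
$$
E\int_0^\infty f(t,x_t)\,dt\le Nr^{2-(d+2)/p_2}\|f\|_{p_2}.
$$
This extends to all Borel $f\ge0$ vanishing outside the annulus. Since
$p,q\ge p_2$, H\"older's inequality bounds the right-hand side by
$$
Nr^{2-4/p-(d-2)/q}\|f\|_{L_{p,q}}.
$$
The exponent of $r$ is positive. Summing over $r=2^{-k}r_0$, we obtain for every
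Borel $f\geq0$
\begin{equation}\label{near}
E\int_0^\infty(fI_{Q_{r_0}(z_0)})(t,x_t)\,dt\le N\|f\|_{L_{p,q}} .
\end{equation}

Finally, cover $[0,T]\times\bR^d$ by cylinders $Q^k$ of radius $r_0/2$ that meet
this strip and are centered at the points of a lattice. Let $\gamma_k$ be the
first time at which $(t,x_t)\in\bar Q^k$. Conditionally on the path up to
$\gamma_k$, the process is a solution started from $(\gamma_k,x_{\gamma_k})$, and
$Q^k\subset Q_{r_0}(\gamma_k,x_{\gamma_k})$. By \eqref{near},
$$
E\int_0^Tf(t,x_t)\,dt\le N\|f\|_{L_{p,q}}\sum_kP(\gamma_k<\infty).
$$
The sum is at most $N$, because all moments of $\sup_{t\le T+1}|x_t-x_0|$ are
bounded.
\end{proof}

\section{Proof of Theorem \ref{counter}}\label{seccounter}

In this section $x\in\bR^2$ and $z=(z^0,z^1,z^2)=(t,x^1,x^2)$. Put
$$
P_0=-\partial_t,\qquad P_1=D_{11},\qquad P_2=D_{22}.
$$
A field $W=(A,B)$ with values in $\bR^3\times\bR^3$ is called \emph{balanced} if
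$$
\sum_{i=0}^2P_iA_i=\sum_{i=0}^2P_iB_i=0 .
$$
If $A_0>0$, the first equation says that $A_0$ solves the Fokker--Planck equation
with the matrix $\diag(A_1/A_0,A_2/A_0)$. If moreover $B$ is parallel to $A$ at
each point, then $B_0$ solves the same equation. We will find such a field in
which $B_0$ is nonzero and has compact support.

For $A,r\in\bR^3$ we write
$$
[A;r]=\big(A,(r_0A_0,r_1A_1,r_2A_2)\big),\qquad
\osc r=\max_ir_i-\min_ir_i ,\qquad\one=(1,1,1).
$$
A \emph{splitting in direction $i$} of a point $W=(A,B)\in\bR^6$ is a
representation of $W$ as a finite convex combination of points that have the same
$A_i$ and $B_i$ as $W$. We say that $W$ \emph{reduces} to a finite family of
points if the family is obtained from $W$ by finitely many successive splittings,
in any directions.

Let $\varepsilon\in(0,1/2)$ and let $n\ge2$ be an integer to be chosen later.
Introduce the bounded convex open set
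$$
\cO=\{A:\ 1/2<A_0<2,\quad1/2<A_1<4^{n+1},\quad|A_2-A_0|<\varepsilon A_0\},
$$
and put $\alpha_\pm=1\pm\varepsilon/2$ and $A^\pm=(1,1,\alpha_\pm)\in\cO$. The
example rests on the following algebraic lemma.

\begin{lemma}\label{contract}
There is a continuous function $C:\cO\to[1,\infty)$, with $C(A^\pm)$ bounded by a
constant $C_\varepsilon$ independent of $n$, that has the following property.
Every point $[A;r]$ with $A\in\cO$ reduces to points $[\tilde A;\tilde r]$ with
$$
\tilde A\in\cO,\qquad|\tilde r_0-r_0|\le C(A)\osc r,
$$
and for each of them either $\osc\tilde r=0$, or
$$
\tilde A\in\{A^+,A^-\}\quad\text{and}\quad\osc\tilde r\le n^{-1}C(A)\osc r .
$$
\end{lemma}

\begin{proof}
\emph{Step 1: the case $r_0=r_2$ with a special $A$.} Fix a sign. Put
$Z_n=[(1,4^n,\alpha_\pm);n\one]$, and for $k=n-1,\dots,0$ define
\begin{align*}
Y_k&=\tfrac12Z_{k+1}+\tfrac12[A^\pm;(k-1,k,k+1)],\\
Z_k&=\tfrac12Y_k+\tfrac12[A^\pm;(k,k,k-1)].
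\end{align*}
All these points have $A_0=1$ and $A_2=\alpha_\pm$. By induction,
$(r_0,r_2)=(k,k+1)$ for $Y_k$ and $(r_0,r_2)=(k,k)$ for $Z_k$. Hence the first
line is a splitting in direction $2$, and the second is a splitting in direction
$0$.

So $Z_0$ reduces to $Z_n$, which has weight $4^{-n}$, and to points with
$A=A^\pm$, $\osc r\le2$, $|r_0|\le n$, and $r_1\ge0$. Consequently $Z_0$ has
$A_1=m:=2-4^{-n}$ and $B_1\ge n$, that is,
$$
Z_0=[(1,m,\alpha_\pm);(0,R,0)],\qquad R\ge n/2 .
$$
For any $c,s\in\bR$ the linear map $(A,B)\mapsto(A,cA+sB/R)$ preserves splittings.
Therefore
$$
T^\pm(c,s):=[(1,m,\alpha_\pm);(c,c+s,c)]
$$
reduces to one point with $\tilde A=(1,4^n,\alpha_\pm)$ and $\osc\tilde r=0$, and to
points with $\tilde A=A^\pm$ and $\osc\tilde r\le4|s|/n$. All of them satisfy
$|\tilde r_0-c|\le2|s|$.

\emph{Step 2: the general case.} Let
$$
\nu=\frac{\dist(A,\partial\cO)}{100A_1}<\frac1{50},\qquad A'=(A_0,m,A_2).
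$$
First split in direction $0$:
$$
[A;r]=\nu[A';r']+(1-\nu)[A'';r_0\one],
$$
where
$$
A''=\frac{A-\nu A'}{1-\nu},\qquad r_i'=r_0+\frac{A_i(r_i-r_0)}{\nu A_i'} .
$$
Then split in direction $1$:
$$
[A';r']=\nu T^+(r_1'-s_+,s_+)+\nu T^-(r_1'-s_-,s_-)+(1-2\nu)[A''';r_1'\one],
$$
where $A'''=(A'-2\nu(1,m,1))/(1-2\nu)$ and $s_\pm$ are found from
$$
\nu(s_++s_-)=A_0(r_1'-r_0'),\qquad
\nu(\alpha_+s_++\alpha_-s_-)=A_2(r_1'-r_2').
$$
To verify these two identities, compare the vectors $A$ on both sides, and then
the vectors $B-r_0A$ for the first identity and $B-r_1'A$ for the second.

We have $|A''-A|\le5\nu A_1$, $|A'''-A'|\le5\nu$, and
$\dist(A',\partial\cO)\ge\dist(A,\partial\cO)$. Hence $A'',A'''\in\cO$. Since
$\alpha_+-\alpha_-=\varepsilon$, with an absolute constant $N$ we have
$$
\osc r'\le NA_1\nu^{-1}\osc r,\qquad
|s_\pm|\le N\varepsilon^{-1}\nu^{-1}\osc r' .
$$
Applying Step 1 to $T^\pm$, we obtain the assertion with
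$C(A)=N_0A_1\varepsilon^{-1}\nu^{-2}$, where $N_0$ is an absolute constant.
Finally, $\dist(A^\pm,\partial\cO)\ge\varepsilon/4$, so that $C(A^\pm)$ is bounded
independently of $n$.
\end{proof}

We now fix $n\ge2C_\varepsilon$ and introduce the open set
$$
\cV=\{[A;r]:\ A\in\cO,\quad|r_0|+2C(A)\osc r<1\}.
$$
Let $[A;r]\in\cV$. Apply Lemma \ref{contract} to this point, then to all the
resulting points with $\osc\tilde r\ne0$, and so on. After $k$ rounds all points
satisfy
$$
\osc\tilde r\le2^{-k}C(A)\osc r,\qquad
|\tilde r_0|\le|r_0|+2C(A)\osc r<1 ,
$$
and $\tilde A=A^\pm$ unless $\osc\tilde r=0$. For large $k$ they all lie in $\cV$.
Put $F(W)=|A\times B|$, which vanishes when $\osc r=0$. We have shown that
\begin{equation}\label{reduce}
\begin{gathered}
\text{every point of $\cV$ reduces to points of $\cV$}\\
\text{at which $F$ is as small as we wish.}
\end{gathered}
\end{equation}

Call a segment in $\bR^6$ \emph{admissible} if $A_i$ and $B_i$ are constant on it
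for some $i$. Let $\cV_0=\cV$, let $\cV_{k+1}$ be the union of all admissible
segments, possibly degenerate, with endpoints in $\cV_k$, and let
$\cU=\bigcup_k\cV_k$. Small translations of segments show that each $\cV_k$ is
open. Thus $\cU$ is open and contains every admissible segment with endpoints in
$\cU$. It is contained in the bounded convex set
$\{A\in\cO,\ |B_i|<A_i\text{ for all }i\}$.

Let $\Pi=(1,2)\times(-1,1)^2$ and let $\Phi$ be the space of balanced fields of
class $C_0^\infty(\Pi)$. Testing the equations against $t$, $(x^1)^2$, and
$(x^2)^2$, we see that such fields have zero mean. By a \emph{copy} of $\Pi$ or of
$\phi\in\Phi$ we mean its image under a translation and a parabolic dilation of
the variable $z$. Copies of balanced fields are balanced. For $W\in\cU$ put
$$
\hat F(W)=\inf\Big\{\frac1{|\Pi|}\int_\Pi F(W+\phi)\,dz:\
\phi\in\Phi,\ W+\phi(z)\in\cU\text{ for all }z\Big\}.
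$$

\begin{lemma}\label{envelope}
We have $\hat F=0$ on $\cU$.
\end{lemma}

\begin{proof}
Clearly $0\le\hat F\le F$. It suffices to prove that $\hat F$ is convex on
admissible segments in $\cU$. Indeed, if a point reduces to points of $\cU$, then
all intermediate points are in $\cU$. Jensen's inequality and \eqref{reduce} then
give $\hat F=0$ on $\cV$, and induction gives $\hat F=0$ on each $\cV_k$.

Let $W=\mu W'+(1-\mu)W''$, where $\mu\in(0,1)$, $W',W''\in\cU$, and the difference
$V=W'-W''=(A,B)$ has $A_i=B_i=0$. Take a smooth $1$-periodic function $\eta$ with
zero mean and values in $[-\mu,1-\mu]$, which equals $1-\mu$ and $-\mu$ on
intervals of lengths close to $\mu$ and $1-\mu$, respectively. Take
$\zeta\in C_0^\infty(\Pi)$ with $0\le\zeta\le1$, equal to $1$ on a box that nearly
fills $\Pi$. Let $\chi_k(z^i)$ be the periodic solution of
$P_i\chi_k=\eta(kz^i)$ with zero mean, and put $\psi_k=\zeta\chi_k$. Define the
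first three components of a field $\phi_k$ by
$$
A_jP_i\psi_k\quad\text{in position }j\ne i,\qquad
-\sum_{j\ne i}A_jP_j\psi_k\quad\text{in position }i,
$$
and the last three in the same way with $B$ in place of $A$. Then $\phi_k\in\Phi$.

As $k\to\infty$, we have $\chi_k\to0$ uniformly, and also $\chi_k'\to0$ uniformly if
$i\ne0$. Hence $\phi_k-\zeta\eta(kz^i)V\to0$ uniformly, and this difference
vanishes inside the box where $\zeta=1$. So for large $k$ the field $W+\phi_k$ takes
values in $\cU$, and it equals $W'$ and $W''$ on open sets whose relative measures
are close to $\mu$ and $1-\mu$. Fill these two sets, up to small measure, with
finitely many disjoint copies of $\Pi$. On them add copies of fields that almost
attain $\hat F(W')$ and $\hat F(W'')$, respectively. Since $F$ is bounded on $\cU$,
we conclude that $\hat F(W)\le\mu\hat F(W')+(1-\mu)\hat F(W'')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
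Let $g(t,x)=(4\pi t)^{-1}e^{-|x|^2/(4t)}$. On $\bar\Pi$ we have $1/2<20g<2$, so
$W^*=(20g\one,0)$ is a balanced field that maps $\bar\Pi$ into $\cV$. Let $X_0$ be
the set of fields $W^*+\phi$, $\phi\in\Phi$, with values in $\cU$, and let $X$ be
its closure in the weak topology of $L_2(\Pi)$. Then $X$ is a compact metrizable
space.

We claim that every $W\in X$ is the weak limit of fields $W_k\in X_0$ with
\begin{equation}\label{approx}
\int_\Pi F(W_k)\,dz\to0 .
\end{equation}
It is enough to consider $W\in X_0$. Fix $\kappa>0$. For each point $V$ of the
compact set $W(\bar\Pi)\subset\cU$, Lemma \ref{envelope} provides $\phi_V\in\Phi$
such that $V+\phi_V$ has values in $\cU$ and the average of $F(V+\phi_V)$ is less
than $\kappa$. Both properties persist if $V$ is replaced with any function taking
values in a sufficiently small ball about $V$. Finitely many such balls cover
$W(\bar\Pi)$. Divide $\Pi$ into $l^4$ copies of itself with dilation factor $1/l$.
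For large $l$, the field $W$ maps each piece into one of these balls, and on this
piece we add the copy of the corresponding $\phi_V$. We obtain an element of $X_0$
for which the average of $F$ is less than $\kappa$. It converges weakly to $W$ as
$l\to\infty$, because the $\phi_V$ have zero mean. This proves the claim.

The function $W\mapsto\|W\|_{L_2(\Pi)}$ is a pointwise limit of continuous
functions on $X$, namely of the norms of finite-dimensional projections. By
Baire's theorem its points of continuity are dense in $X$. The set
$\{W\in X:B_0\ne0\}$ is open. It is nonempty, since one can add to $W^*$ a field
with $A=0$ and $B=(D_{11}\psi,\partial_t\psi,0)$, where $\psi\in C_0^\infty(\Pi)$ is
small and nonzero. Take a point of continuity $W=(A,B)$ in this set. The fields
$W_k$ in \eqref{approx} then converge to $W$ strongly. Therefore, a.e. in $\Pi$,
$$
A\times B=0,\qquad A\in\bar\cO,\qquad|B_0|\le A_0 .
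$$
Moreover, $W-W^*$, extended by zero outside $\Pi$, is balanced in $\bR^3$ in the
sense of distributions.

After modifying $W$ on a null set, define in $\Pi$
$$
a=\diag(A_1/A_0,A_2/A_0),\qquad\rho^\pm=(A_0\pm B_0/2)/20 .
$$
Outside $\Pi$ let $a$ be the identity matrix and let $\rho^\pm=g$ for $t>0$. Then
$$
1/4\le a^{11}\le4^{n+2},\qquad|a^{22}-1|\le\varepsilon,\qquad
g/8\le\rho^\pm\le6g .
$$
Since $B$ is parallel to $A$, we have $a^{ii}\rho^\pm=(A_i\pm B_i/2)/20$ in $\Pi$
for $i=1,2$. Consequently,
\begin{equation}\label{FP}
\partial_t\rho^\pm=D_{11}(a^{11}\rho^\pm)+D_{22}(a^{22}\rho^\pm),\qquad t>0 .
\end{equation}
As $\rho^\pm-g$ has compact support, \eqref{FP} shows that $\rho^\pm(t,x)\,dx$ have
versions that are weakly continuous families of probability measures, starting
from the Dirac measure at the origin.

By the superposition principle (\cite[Theorem 2.6]{Fi},
\cite[Theorem 2.5]{Tr}), such a solution of a Fokker--Planck equation with bounded
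Borel coefficients is the family of one-dimensional distributions of a solution of
the corresponding It\^o equation. The two solutions so obtained are different,
because $\rho^+-\rho^-=B_0/20\ne0$. This proves (i).

The function $v=\rho^+-\rho^-$ is bounded and has compact support. By \eqref{FP},
$\int vLu\,dz=0$ for all smooth $u$, and by mollification the same is true for
$u\in W^{1,2}_{1,\rm loc}$. So (ii) holds for any $f\in C_0^\infty$ with
$\int vf\,dz\ne0$.

It remains to normalize the trace. The change of variable $x^1\mapsto\mu x^1$
multiplies $a^{11}$ by $\mu^2$, does not affect $a^{22}$, and preserves (i) and
(ii). With $\mu^2=4^{-n-2}\varepsilon$ we get a uniformly nondegenerate matrix for
which $|\tr a-1|\le2\varepsilon$. Since $\varepsilon$ is arbitrary, the proof is
complete.
\end{proof}

\end{document}
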